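\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\db}{\bar\partial}

\begin{document}

\title[On simply connected Einstein manifolds]{On simply connected Einstein manifolds with negative scalar curvature and generic holonomy}
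\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed, simply connected Einstein manifolds with negative scalar curvature and holonomy $SO(n)$, for every even $n\geq8$ and every sufficiently large odd $n$. Infinitely many homotopy types occur in each of these dimensions. The manifolds are blowups of quotients of products of hyperbolic spaces, and the local models come from toric Kähler geometry.
\end{abstract}

\maketitle

Since the work of Aubin and Yau \cite{Aub78,Yau78}, closed simply connected manifolds with $\Ric=-g$ have been known in abundance: projective hypersurfaces of large degree are examples. These metrics are Kähler. The other sources of closed negative Einstein manifolds in the literature are locally symmetric spaces, Dehn fillings of hyperbolic manifolds \cite{And06,Bam12} and branched covers of hyperbolic manifolds \cite{FP20,HJ24}, see \cite[\S1.1]{FP20}. All of these are aspherical. The recent progress on simply connected Einstein manifolds \cite{LS26,Ozu26} concerns positive scalar curvature, and its application to manifolds with Einstein metrics of both signs \cite{LL26} relies on Kähler metrics for the negative sign.

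This leaves the negative counterpart of the well-known question on the holonomy of closed Ricci flat manifolds: in which dimensions does there exist a closed, simply connected Einstein manifold with negative scalar curvature and generic holonomy? Products are excluded, so an example in one dimension says nothing about the others. We answer the question in all but finitely many dimensions.

\begin{mthm}\label{thm:A}
There is an integer $n_0$ with the following property. Suppose that $n\geq n_0$, or that $n$ is even and $n\geq8$. Then there are closed simply connected $n$-manifolds, with arbitrarily large second Betti number, which carry a metric with $\Ric=-g$ and holonomy $SO(n)$. For $n\geq n_0$ the metrics can be chosen strictly stable.
\end{mthm}

The proof gives no explicit value of $n_0$, and we make no claim in the remaining dimensions.

Our local models resemble a construction of Biquard and Gauduchon \cite{BG23}. They describe Einstein metrics which are not Kähler through an auxiliary toric Kähler metric, whose moment polytope is encoded by a convex piecewise linear function. Adding a linear piece blows up a fixed point. The Einstein equation survives, at the cost of a large cone angle around the new divisor \cite[Theorem B]{BG23}, and smoothness becomes a Delzant condition for a lattice which one is free to choose. We construct a similar blowup with a negative Einstein constant and in higher dimensions.

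\begin{mthm}\label{thm:B}
Let $X=H_1\times\cdots\times H_r$ be a product of real hyperbolic spaces of dimensions $m_i$, each with $\Ric=-g$. Let $Z=Z_1\times\cdots\times Z_r$, where $Z_i\subset H_i$ is totally geodesic of codimension $2$, and let $k>r$ be an integer. Suppose that we are in one of the following cases:
\begin{itemize}
\item[(I)] $r\geq3$ and all the $m_i$ are equal to $2$;
\item[(II)] $r\geq2$, $k\geq k_0(r)$, and all the $m_i$ are at least $m_0(r,k)$.
\end{itemize}
Then the blowup of $X$ along $Z$ has an Einstein metric which is asymptotic to $X$ and has cone angle $2\pi k$ around the exceptional locus. Its quotient by $\Z_k$ is smooth, complete and strictly stable. More precisely it is a cap in the sense of definition \ref{def:cap}.
\end{mthm}

Both cases are governed by one polytope, an orthant with its corner cut off. The harmonic generating function of \cite{BG23} is special to Ricci flat 4-manifolds. In case (I) we use a superposition over the lattice points of the polytope, which is then corrected by the theorem of Cheng and Yau \cite{CY80}. In case (II) the Einstein metric is not Kähler, and its dimension may be odd. It is close to a warped product, whose base is an expanding Kähler-Ricci soliton of Feldman, Ilmanen and Knopf \cite{FIK03} and whose warping factors are affine functions of the moment map. That solitons are limits of Einstein warped products with fibres of large dimension is a known principle, see \cite{Cas12}, and \cite{EST13} for a related limit in relativity.

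To prove theorem \ref{thm:A} we insert these models along the singular locus of an arithmetic orbifold $\Gamma\backslash X$. The models keep a fixed size and the orbifold becomes large, so the obstructions to gluing small bubbles \cite{BK17,MV20} do not appear. This is the scheme of Fine and Premoselli \cite{FP20}, which is the closest earlier work. As in \cite{HJ24}, we make the error small in $L^2$ by keeping the singular locus small compared with its collar. The difference is that our lattices have higher rank. The blowup kills the torsion elements, and the normal subgroup theorem of Margulis then forces the fundamental group to be finite, much as for resolved Hilbert modular surfaces. In case (I) each model is Kähler, but we arrange that two of them are Kähler for incompatible complex structures of $X$. The idea of mixing complex structures goes back to the question of Page studied in \cite{BK17}.

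\subsubsection*{Overview of the paper} Section \ref{sec:prelim} sets up the equation and defines the local models, which we call caps. Theorem \ref{thm:B} is proved in section \ref{sec:kahler} in case (I) and in section \ref{sec:large} in case (II). The orbifolds are constructed in section \ref{sec:lattices} and the gluing is done in section \ref{sec:gluing}. In section \ref{sec:holonomy} we study the fundamental group and the holonomy, which finishes the proof of theorem \ref{thm:A}.

\section{Einstein metrics and blowups}
\label{sec:prelim}

\subsection{The equation}

We write $\Delta=\tr\nabla^2$ and $\Delta_f=\Delta+\nabla_{\nabla f}$. Norms of tensors are Hilbert-Schmidt norms. On symmetric 2-tensors we have the operators
\[ (\mathring Rh)_{ij}=R_{iajb}h^{ab},\qquad L=\nabla^*\nabla-2\mathring R, \]
with the sign convention $\mathring Rg=\Ric$. We write $L\geq\kappa$ if $\int\langle Lh,h\rangle\geq\kappa\int|h|^2$ for all compactly supported $h$, and we call an Einstein metric \emph{strictly stable} if this holds for some $\kappa>0$. The function $\lambda_g$ is the maximum of $0$ and the largest eigenvalue of $\mathring R$. We fix a smooth function $\chi:\R\to[0,1]$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,+\infty)$.

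Let $\bar g$ be a background metric, with error $e=\Ric_{\bar g}+\bar g$. For $g=\bar g+h$ let $V^c=g^{ab}(\Gamma_{ab}^c-\bar\Gamma_{ab}^c)$ be the DeTurck vector field. By \cite[Lemma 2.1]{Shi89},
\begin{equation}\label{eq:E}
\mathcal E(h):=2(\Ric_g+g)-\mathcal L_Vg=2e+Lh+e\circ h+h\circ e+Q(h),
\end{equation}
where the operators on the right are those of $\bar g$ and, with $p=g^{-1}-\bar g^{-1}$,
\begin{align*}
Q(h)_{ij}={}&-p^{ab}\nabla_a\nabla_bh_{ij}+2(p+h)^{ab}R_{iajb}+p^{ab}(h_i^cR_{jacb}+h_j^cR_{iacb})\\
&-g^{ab}g^{cd}\big(\tfrac12\nabla_ih_{ca}\nabla_jh_{db}+\nabla_ah_{jc}\nabla_dh_{ib}-\nabla_ah_{jc}\nabla_bh_{id}\\
&\hspace{5em}-\nabla_jh_{ca}\nabla_bh_{id}-\nabla_ih_{ca}\nabla_bh_{jd}\big).
\end{align*}
No trace of $\nabla h$, $\nabla^2h$ or $\Rm$ occurs in $Q$. So for $|h|\leq\frac12$ the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:Q}
|Q(h)|\leq C\big(|h||\nabla^2h|+|\nabla h|^2+|\Rm||h|^2\big)
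\end{equation}
with $C$ \emph{independent of the dimension}. The same is true of the corresponding estimates for $Q(h)-Q(h')$ and for Hölder norms.

\begin{lem}\label{lem:gauge}
If $\mathcal E(h)=0$ and $|V|_g$ attains its maximum, then $V=0$ and $\Ric_g=-g$.
\end{lem}
\begin{proof}
We calculate with $g$. The contracted Bianchi identity applied to $\Ric+g=\frac12\mathcal L_Vg$ gives $\Delta V+\Ric(V)=0$. Moreover $\Ric(V,V)=-|V|^2+\frac12V(|V|^2)$. Hence
\[ \tfrac12\Delta|V|^2+\tfrac12V(|V|^2)=|\nabla V|^2+|V|^2, \]
and $V$ vanishes at a maximum of $|V|$.
\end{proof}

\subsection{The product}

Let $(X,g_X)$ and $Z$ be as in theorem \ref{thm:B}. The factor $H_i$ has metric $g_i$, tangent bundle $T_i$ and sectional curvature $-\delta_i$, where $\delta_i=1/(m_i-1)$. We write $\nabla^{(i)}$ for the covariant derivative along $T_i$. The splitting of $S^2T^*X$ into the bundles $\R g_i$, $S^2_0T_i^*$ and $T_i^*\otimes T_j^*$ ($i<j$) is parallel and preserved by $L$.

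\begin{lem}\label{lem:bochner}
On $X$, and on its smooth quotients by discrete subgroups of $\Isom_0(X)$, one has $L\geq2$ on $\R g_i$ and on $T_i^*\otimes T_j^*$. For compactly supported sections of $S^2_0T_i^*$ one has
\[ \int\langle Lh,h\rangle\geq(1-\delta_i)\int|h|^2+\sum_{j\neq i}\int|\nabla^{(j)}h|^2 . \]
\end{lem}
\begin{proof}
The operator $\mathring R$ equals $-1$ on $\R g_i$, $0$ on $T_i^*\otimes T_j^*$ and $\delta_i$ on $S^2_0T_i^*$. Since $T_i$ is parallel we can integrate by parts along $T_i$, and the other $T_j$ are flat in these directions. On $T_i^*\otimes T_j^*$ the Bochner formula for 1-forms gives $\int|\nabla^{(i)}h|^2\geq\int|h|^2$, and similarly for $j$. On $S^2_0T_i^*$ the Weitzenböck formula for 1-forms with values in $T_i^*$ \cite[12.69]{Bes87} gives
\[ \int|\nabla^{(i)}h|^2\geq\int\langle\mathring Rh-\Ric\circ h,h\rangle=(1+\delta_i)\int|h|^2. \qedhere \]
\end{proof}

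\subsection{Caps}

Let $\partial_{\theta_i}$ generate the rotations of $H_i$ around $Z_i$, let $\xi=\sum\partial_{\theta_i}$, and let $\sigma=\exp(\frac{2\pi}k\xi)$. The centralizer of $\sigma$ in $\Isom_0(X)$ is
\[ G=\mathbb T^r\times\Isom_0(Z_1)\times\cdots\times\Isom_0(Z_r), \]
and $X$ is $G$-equivariantly diffeomorphic to $\C^r\times Z$. Let $B$ be the blowup of $\C^r/\Z_k$ at the origin. It is the total space of $\cO(-k)$ over $E=\C P^{r-1}$. We use for $B$ the polytope
\begin{equation}\label{eq:P}
P=\{\mu\in\R^r:\ \mu_i\geq0,\ \mu_1+\cdots+\mu_r\geq k-r\}.
\end{equation}
Its support function on the negative orthant is the convex piecewise linear function $(k-r)\max x_i$. Its normals $\partial_{\theta_1},\dots,\partial_{\theta_r},\xi/k$ satisfy the Delzant condition for the lattice $\Z^r+\Z\xi/k$. With the lattice $\Z^r$ they describe a cone angle $2\pi k$ on the blowup of $\C^r$.

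Let $Y=B\times Z$. We identify $Y\setminus(E\times Z)$ equivariantly with the complement in $X/\sigma$ of $Z$, or of a closed tubular neighbourhood of $Z$. Let $\rho$ be the distance to $Z$ in $X$. For large $R$, the subset $\{\rho\leq R\}$ of $Y$ is by definition the complement of $\{\rho>R\}$. It is simply connected.

\begin{defn}\label{def:cap}
A \emph{cap} is a $G$-invariant metric $g_Y$ on $Y$, with $\Ric=-g_Y$, such that:
\begin{itemize}
\item for each $j\geq0$, the function $|\nabla^j(g_Y-g_X)|$ tends to $0$ when $\rho\to\infty$, and is square integrable on the part of $\{\rho>R\}$ lying over a compact subset of $Z$;
\item for some $\kappa>0$, one has $L\geq\kappa$ on the quotient of $Y$ by any discrete subgroup of $G$ acting freely on $Z$.
\end{itemize}
\end{defn}
A cap is complete and has bounded geometry.

\begin{lem}\label{lem:irred}
The holonomy of a cap is irreducible.
\end{lem}
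\begin{proof}
Otherwise $Y=Y_1\times Y_2$ by the de Rham theorem. There is no flat factor, so $\xi$ is a sum of Killing fields of $Y_1$ and $Y_2$ \cite[VI.3.5]{KN63}. Its zero set $E\times Z$ has codimension $2$, so one of the two fields vanishes identically, say the second. The orthogonal projection $\Pi$ on $TY_2$ then kills $\xi$, and it commutes with the curvature endomorphisms.

Take points with $\rho\to\infty$ at which all the $\partial_{\theta_i}$ have the same length for $g_X$. A limit of $\Pi$ is a nonzero orthogonal projection commuting with $\bigoplus\mathfrak{so}(T_i)$, so its image is a sum of some of the $T_i$. It cannot kill the limit of $\xi/|\xi|$, whose component in each $T_i$ has length $r^{-1/2}$.
\end{proof}

\section{The Kähler caps}
\label{sec:kahler}

In this section we treat case (I). Here $X$ is the polydisc $\D^r$, $Z$ is the origin, and we realize $Y$ as the blowup of $\D^r/\Z_k$. The function $s=-\sum\log(1-|z_i|^2)$ is proper on $X$, its covariant derivatives of positive order are bounded, and
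\begin{equation}\label{eq:s}
\omega_X=2i\partial\db s,\qquad \Delta s=r,\qquad |ds|^2\leq r.
\end{equation}
The measure $e^{-2s}\vol_X$ is a multiple of the Lebesgue measure, so $e^{-s}\in L^2$.

\subsection{Superposition}

Summing over the points $\mu\in P\cap\Z^r$ with $\sum\mu_i\equiv-r \bmod k$, we define
\begin{equation}\label{eq:U}
U=k\sum_\mu\prod_{i=1}^r(\mu_i+1)|z_i|^{2\mu_i}=\sum_{\zeta^k=1}\zeta^r\prod_{i=1}^r(1-\zeta|z_i|^2)^{-2}.
\end{equation}

\begin{lem}
The form $\Omega=Ue^{-2s}\omega_X^r$ extends to a smooth volume form on $Y$, and $\omega_0=i\partial\db\log U$ extends to a Kähler form. At infinity, $\omega_0-\omega_X$ and $F=\log(\Omega/\omega_0^r)$ are $O(e^{-2s})$, together with all their covariant derivatives.
\end{lem}
\begin{proof}
At the vertex $(k-r,0,\dots,0)$ we have the coordinates $w=z_1^k$ and $y_i=z_i/z_1$ ($i\geq2$), with Jacobian $k^{-1}z_1^{r-k}$. In these coordinates the density of $\Omega$ is a series, with positive coefficients, in the terms
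\[ |w|^{2(\sum\mu_i+r-k)/k}\prod_{i\geq2}|y_i|^{2\mu_i}. \]
These are squared moduli of holomorphic monomials. Since $k>r$, the monomials $1,w,y_2,\dots,y_r$ all occur. So the density is smooth and positive, and $\omega_0$ is the pullback of the Fubini-Study form by an immersion into $\mathbb P(\ell^2)$. The other vertices are obtained by symmetry.

In the last sum of (\ref{eq:U}) the term $\zeta=1$ is $e^{2s}$, and the other terms are smooth on the closed polydisc. This gives the behaviour at infinity.
\end{proof}

We use the theorem of Cheng and Yau \cite[Theorem 4.4]{CY80}: if $\omega_0$ is complete with bounded geometry and $F$ is bounded with all its derivatives, then the equation
\[ (\omega_0+i\partial\db u)^r=e^{u+F}\omega_0^r \]
has a unique solution $u$ which is bounded with all its derivatives and such that $\omega_Y=\omega_0+i\partial\db u$ is uniformly equivalent to $\omega_0$. In our case $\omega_Y^r=e^u\Omega$, so $\Ric=-g_Y$. By uniqueness $g_Y$ is $\mathbb T^r$-invariant.

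\begin{lem}
All covariant derivatives of $u$ are $O(e^{-s})$. Hence $g_Y$ satisfies the first condition of definition \ref{def:cap}.
\end{lem}
\begin{proof}
Take points going to infinity, lift them to $X$ and move them to the origin by automorphisms. A subsequence of the translates of $u$ converges to a solution of the same problem on $X$ with $F=0$, which vanishes by uniqueness. So $u$ and its derivatives tend to $0$ at infinity.

The equation can be written $\mathcal Du-u=F$, where $\mathcal D=\int_0^1\tr_{\omega_0+t\,i\partial\db u}i\partial\db\,dt$ is asymptotic to $\frac12\Delta_X$. By (\ref{eq:s}) we have $\Delta_Xe^{-s}\leq0$, so $(\mathcal D-1)e^{-s}\leq-\frac12e^{-s}$ outside a compact set. The maximum principle gives $|u|\leq Ce^{-s}$, and the Schauder estimates give the derivatives.
\end{proof}

\subsection{Stability}

We recall the formulas of Koiso \cite{Koi83}, see also \cite[\S12.J]{Bes87}, for a Kähler metric with $\Ric=-g$. The operator $L$ preserves Hermitian and skew-Hermitian tensors. On the former, viewed as $(1,1)$-forms, it is the Hodge Laplacian plus $2$. On the latter, viewed in $\Omega^{0,1}(T^{1,0})$, it is twice $\Box=\db\db^*+\db^*\db$. In particular $L\geq0$. The next argument is close in spirit to \cite{BR09}.

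\begin{prop}
The metric $g_Y$ is strictly stable.
\end{prop}
\begin{proof}
The spectrum of the hyperbolic plane starts at $\frac14$, so $L\geq\frac14$ on $X$ by lemma \ref{lem:bochner}. Therefore $0$ is not in the essential spectrum of $L$ on $Y$. It remains to prove that an $L^2$ form $\phi\in\Omega^{0,1}(T^{1,0}Y)$ with $\db\phi=\db^*\phi=0$ vanishes. We can suppose that $\phi$ is a weight vector for the circle generated by $\xi$.

We first solve $\db\Xi=\phi$ outside $E$. Lift $\phi$ to $\D^r\setminus\{0\}$. Since $r\geq3$ we have $H^1(\D^r\setminus\{0\},\cO)=0$, so $\phi=\db\Xi_1$ there. Let $\chi_0$ have compact support and equal $1$ near the origin. Then $\phi'=\phi-\db(\chi_0\Xi_1)$ is a smooth, $\db$-closed, $L^2$ form on $X$. On $X$ the operator $\Box$ is the sum of the nonnegative operators $\Box_l$ of the factors. On the component along $d\bar z_j\otimes\partial_{z_i}$ we have $\Box_l\geq\frac18$ for any $l\neq i,j$. So $\Box$ is invertible, and $\Xi_2=\db^*\Box^{-1}\phi'$ is a smooth $L^2$ solution of $\db\Xi_2=\phi'$. Let $\Xi$ be the component of $\chi_0\Xi_1+\Xi_2$ which has the weight of $\phi$. It descends to $Y\setminus E$, is $L^2$ at infinity, and satisfies $\db\Xi=\phi$.

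We now show that $\Xi$ is smooth across $E$. On a small coordinate polydisc centred at a point of $E=\{w=0\}$, the form $\phi$ has a smooth primitive with the same weight. Its difference with $\Xi$ is holomorphic for $w\neq0$ and has a fixed weight, so it is meromorphic. The polar parts agree on overlaps. If the highest order of a pole were $j\geq1$, the leading coefficients would form a nonzero holomorphic section of
\[ T^{1,0}Y|_E\otimes\cO(-jk)=\big(T^{1,0}E\otimes\cO(-jk)\big)\oplus\cO(-(j+1)k). \]
There is no such section, since $r\geq3$ and $jk\geq2$.

So $\Xi$ is smooth and $L^2$ on the complete manifold $Y$, and $\|\phi\|^2=\langle\Xi,\db^*\phi\rangle=0$.
\end{proof}

Since $Z$ is a point there are no other quotients to consider, and case (I) of theorem \ref{thm:B} is proved.

\section{The caps in large dimension}
\label{sec:large}

We turn to case (II). Put $d_i=\dim Z_i=m_i-2$. On $\C^r$ we use the moments $\mu_i=\frac12|z_i|^2$ and their sum $t=\sum\mu_i$. The metric of $X=\C^r\times Z$ is
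\begin{equation}\label{eq:gX}
g_X=g_{\C^r}-\sum\delta_i\frac{d\mu_i^2}{w_i^2}+\sum w_i^2g_{Z_i},\qquad w_i^2=1+2\delta_i\mu_i .
\end{equation}
Here $w_i=\cosh(\sqrt{\delta_i}\rho_i)$, where $\rho_i$ is the distance to $Z_i$. We will replace $g_{\C^r}$ in this formula by a toric Kähler metric with moment polytope $P$.

\subsection{The soliton}

Consider the Calabi ansatz
\begin{equation}\label{eq:calabi}
\frac{dt^2}{2\varphi(t)}+2\varphi(t)\eta^2+2t\,g_{FS},\qquad \eta=t^{-1}\sum\mu_id\theta_i,
\end{equation}
where $g_{FS}$ has holomorphic sectional curvature $4$. This is a Kähler metric with moments $\mu_i$, and $\varphi=t$ gives $g_{\C^r}$. The soliton equation
\begin{equation}\label{eq:soliton}
\Ric-\nabla^2t+g=0
\end{equation}
reduces to the linear equation $\varphi'+(1+\frac{r-1}t)\varphi=t+r$. We take the solution
\[ \varphi=t(1-\psi),\qquad \psi=(t_0/t)^re^{t_0-t},\qquad t_0=k-r . \]
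We have $\varphi(t_0)=0$ and $\varphi'(t_0)=k$, so the cone angle along $t=t_0$ is $2\pi k$. After division by $\Z_k$ we get a smooth metric $g_K$ on $B$, with moment polytope $P$. It is one of the solitons of \cite{FIK03}. The point of taking $k$ large is that the stability of $g_K$ then follows from a scalar inequality.

\begin{lem}\label{lem:barrier}
If $k\geq k_0(r)$, there is a smooth compactly supported function $\beta(t)\geq0$ on $B$ such that $W_0=e^{-3t/4}+\beta$ satisfies, for the metric $g_K$,
\[ -\Delta_tW_0-2\lambda_{g_K}W_0\geq W_0. \]
\end{lem}
\begin{proof}
Let $u=t\psi$. The curvature of (\ref{eq:calabi}) depends linearly on three functions. The plane $F$ spanned by $\partial_t$ and $\xi$ has sectional curvature
\[ A=-\varphi''=u''=\psi\Big(t+2(r-1)+\frac{r(r-1)}t\Big). \]
A plane spanned by a vector of $F$ and a vector of $F^\perp$ has curvature $\psi'/2$. The holomorphic sectional curvature on $F^\perp$ is $2\psi/t$. So if $t_0\geq1$, we have $\Rm=A\,R_F+R'$, where $R_F$ is the tensor of constant curvature $1$ on $F$, the restriction of $R'$ to $F$ vanishes, and $|R'|\leq C\psi$ with $C=C(r)$.

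The operator $\mathring R_F$ has the eigenvalue $1$ on $g_F$ and is nonpositive on the orthogonal complement, and $\langle\mathring R'g_F,g_F\rangle=0$. Write $h=xg_F/\sqrt2+h'$ with $h'\perp g_F$. If $t_0\geq2C$, then $A\geq t\psi\geq2C\psi$ and
\[ \langle\mathring Rh,h\rangle\leq Ax^2+C\psi(2|x||h'|+|h'|^2)\leq\Big(A+\frac{2C^2\psi^2}A\Big)|h|^2 . \]
Therefore $\lambda_{g_K}\leq A+2C^2/t$.

On functions of $t$ we have $\frac12\Delta_t=t(1-\psi)\partial_t^2+(t+r)\partial_t$. The function $u$ is a multiple of $t^{1-r}e^{-t}$, so $tu''+(t+r)u'=-u$. Since $t\psi u''=Au$, we get
\[ -\Delta_tu-2Au=2u. \]
Let $\mathcal P=-\Delta_t-2\lambda_{g_K}-1$. If also $t_0\geq8C^2$, we obtain $\mathcal Pu\geq\frac12u$.

The function $v=e^{-3t/4}$ satisfies $-\Delta_tv\geq\frac38tv$, so $\mathcal Pv\geq v$ outside a compact set. Choose $c>0$ such that $\mathcal P(v+cu)\geq0$ everywhere, and put $\beta=c\chi(t-t_1)u$. The derivatives of the cutoff contribute to $\mathcal P\beta$ a term $O(tu)$, supported in $[t_1,t_1+1]$. For large $t_1$ it is smaller than $v$, and then $\mathcal P(v+\beta)\geq0$.
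\end{proof}

\subsection{The approximate solution}

Fix $k$ and $\beta$. For large $T$, let $g_T$ be the metric (\ref{eq:calabi}) with $\psi$ replaced by $\chi(t-T)\psi$. We define metrics on $B$ and on $Y$ by
\[ b=g_T-\sum\delta_i\frac{d\mu_i^2}{w_i^2},\qquad \bar g=b+\sum w_i^2g_{Z_i}. \]
By (\ref{eq:gX}) we have $\bar g=g_X$ for $t\geq T+1$. Put
\[ f=\sum d_i\log w_i,\quad a_i=\sqrt{d_i}\,d\log w_i,\quad \hat g_i=d_i^{-1/2}w_i^2g_{Z_i},\quad W=e^{-3f/4}+\beta . \]
The volume form of $\bar g$ is $e^f\vol_b\vol_Z$, and on functions on $B$ the Laplacian of $\bar g$ is the operator $\Delta_f$ of $b$. The tensors $\hat g_i$ have norm $1$. Let $m=\min m_i$. For fixed $T$ and $m\to\infty$,
\begin{equation}\label{eq:conv}
b\to g_T,\quad d_i\log w_i\to\mu_i,\quad f\to t,\quad a_i\to0\qquad\text{in }C^\infty(\{t\leq T+2\}).
\end{equation}
From now on $T$ is large and $m$ is large in terms of $T$. A bound is called \emph{uniform} if its constant is independent of such $T$ and $m_i$.

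\begin{lem}\label{lem:approx}
The following properties hold.
\begin{enumerate}
\item The injectivity radius of $b$ is uniformly bounded below. The curvature of $b$, the forms $a_i$ and the Hessian of $f$ on $B$ are uniformly bounded in $C^3$, and $|df|^2\leq C(1+f)$. The curvature of $\bar g$ and its derivative along $B$ are uniformly bounded.
\item $-\Delta_{\bar g}W-2\lambda_{\bar g}W\geq\frac12W$.
\item The tensor $e=\Ric_{\bar g}+\bar g$ and its derivative along $B$ are bounded by $\varepsilon W$, where $\varepsilon$ can be made arbitrarily small.
\end{enumerate}
\end{lem}
\begin{proof}
Consider first the region $t\geq T+1$. There $e=0$, $\beta=0$, and $b$ is locally a product of planes of curvature $-\delta_i$. We have $|\Rm_{\bar g}|^2\leq4r$ and $\lambda_{\bar g}=\max\delta_i$. By scaling, $|\nabla^j\log w_i|\leq C_j\delta_i^{j/2}$ on $B$ for $j\geq1$, and $\tanh^2\leq2\log\cosh$ gives $|df|^2\leq2f$. This proves (1). Moreover $\Delta_bf\geq\sum(1-\delta_i)$, so
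\[ -\Delta_{\bar g}W=\big(\tfrac34\Delta_bf+\tfrac3{16}|df|^2\big)W\geq\tfrac34\sum(1-\delta_i)W, \]
which proves (2).

On $t\leq T+2$ we use the formulas for a warped product. The curvature tensor of $\bar g$ is the sum of that of $b$ and of the following terms:
\begin{itemize}
\item a term between $B$ and $Z_i$, given by $-w_i^{-1}\nabla^2w_i$, of norm $2|\nabla a_i+d_i^{-1/2}a_i^2|$;
\item a term between $Z_i$ and $Z_j$, of norm $2|\langle a_i,a_j\rangle|$;
\item a term of constant curvature $-c_i$ along $Z_i$, where $c_i=\delta_iw_i^{-2}+d_i^{-1}|a_i|^2$.
\end{itemize}
The first two tend to $0$ by (\ref{eq:conv}). The third has norm at most $2d_ic_i$, which is bounded, and the largest eigenvalue of its operator $\mathring R$ is $c_i\to0$. So $\lambda_{\bar g}\leq\lambda_{g_T}+o(1)$. Now $g_T-g_K$ is supported in $t\geq T$, and each of its derivatives is bounded by $e^{-t}$ times a polynomial in $t$ independent of $T$. Hence the bounds (1) hold for $g_T$ independently of $T$, and lemma \ref{lem:barrier} holds for $g_T$ with right hand side $\frac34W_0$. Then (1) and (2) follow from (\ref{eq:conv}). Finally
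\[ e=\Big(\Ric_b-\nabla^2f+b-\sum a_i^2\Big)+\sum\sqrt{d_i}\Big(1-\frac{1-2\delta_i}{w_i^2}-\Delta_f\log w_i\Big)\hat g_i . \]
For fixed $T$ the coefficient of $\hat g_i$ is $O(d_i^{-1/2})$. The first term tends to $\Ric_{g_T}-\nabla^2t+g_T$. By (\ref{eq:soliton}) this limit is supported in $T\leq t\leq T+1$, where it is $O(T^Ce^{-T})$ while $W_0$ is of order $e^{-3T/4}$. This proves (3).
\end{proof}

\subsection{The exact solution}

A $G$-invariant symmetric tensor on $Y$ has the form $h=h_0+\sum v_i\hat g_i$, where $h_0$ is a symmetric tensor on $B$ and the $v_i$ are functions on $B$. So it is a section $(h_0,v)$ of a bundle over $B$ which does not depend on the $m_i$, and $|h|^2=|h_0|^2+\sum v_i^2$.

For a 1-form $\alpha$ on $B$ one has $\nabla\alpha=\nabla^b\alpha+\sum\langle\alpha,a_i\rangle\hat g_i$. The tensor $\hat g_i$ is parallel along $B$, and $\nabla\hat g_i$ is the sum of two permutations of $-d_i^{-1/2}a_i\otimes\hat g_i$. So $\nabla h$ and $\nabla^2h$ are expressed by the derivatives of $(h_0,v)$ on $B$, with uniformly bounded coefficients. In particular
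\[ |\nabla h|^2=|\nabla^bh_0|^2+\sum|dv_i|^2+2\sum|h_0(a_i,\cdot)-d_i^{-1/2}v_ia_i|^2 . \]
Integrating against $e^f\vol_b$, we see that on invariant tensors
\begin{equation}\label{eq:Lred}
L=-\Delta_b-\nabla^b_{\nabla f}+\mathcal A,
\end{equation}
where $\mathcal A$ is a symmetric endomorphism, uniformly bounded in $C^1$.

For $x\in B$ let $\|h\|_{j,x}$ be the scale invariant $C^{j,1/2}$ norm of $(h_0,v)$ on the ball of centre $x$ and radius $c(1+f(x))^{-1/2}$, where $c$ is a small uniform constant. On such a ball $W$ varies by a bounded factor, and after rescaling to unit size the coefficients of (\ref{eq:Lred}) are uniformly bounded. We define $\|h\|_j=\sup_xW(x)^{-1}\|h\|_{j,x}$.

\begin{lem}\label{lem:inverse}
On invariant tensors $L$ has a right inverse, with a uniform bound $\|L^{-1}\Phi\|_2\leq C\|\Phi\|_0$.
\end{lem}
\begin{proof}
Suppose that $Lh=\Phi$ on $\{t\leq j\}$ and that $h=0$ on the boundary. Where $h\neq0$, Kato's inequality gives $-\Delta|h|-2\lambda_{\bar g}|h|\leq|\Phi|$. At a maximum of $|h|/W$, lemma \ref{lem:approx}(2) then gives $\sup|h|/W\leq2\sup|\Phi|/W$. So the Dirichlet problem for the selfadjoint elliptic system (\ref{eq:Lred}) is injective, hence solvable. The Schauder estimates on the rescaled balls are uniform, because the dimension of $B$ is fixed. Letting $j\to\infty$ we get a solution with the required bound. It is the only solution which tends to $0$ at infinity, by the same argument with the function $W+\epsilon$ for a small $\epsilon>0$ depending on the $m_i$, applied in the form $W+\epsilon e^{-f/2}$ to solutions which are $O(W)$: indeed $e^{-f/2}$ is a supersolution for $t\geq T+1$, and $W=o(e^{-f/2})$. Thus the solution of finite norm is unique, and it depends linearly on $\Phi$.
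\end{proof}

\begin{prop}
For $T$ large and $m$ large in terms of $T$, there is a cap $g_Y=\bar g+h$.
\end{prop}
\begin{proof}
Two derivatives cost a factor $1+f$ in our norms, and $(1+f)W$ is uniformly bounded. So (\ref{eq:Q}) gives, for small $h$ and $h'$, a uniform estimate
\[ \|Q(h)-Q(h')\|_0\leq C(\|h\|_2+\|h'\|_2)\|h-h'\|_2 . \]
By lemmas \ref{lem:approx} and \ref{lem:inverse}, if $\varepsilon$ is small then the map $h\mapsto-L^{-1}(2e+e\circ h+h\circ e+Q(h))$ is a contraction of a ball $\|h\|_2\leq C\varepsilon$. Its fixed point is smooth and satisfies $\mathcal E(h)=0$. The function $|V|$ is defined on $B$ and tends to $0$ at infinity. By lemma \ref{lem:gauge}, $V=0$ and $g_Y$ is Einstein.

We check the stability. Since $V=0$, we have $\Delta_{g_Y}W=g_Y^{ab}\nabla_a\nabla_bW$, where $\nabla$ is the connection of $\bar g$. As $|\nabla^2W|\leq C(1+f)W$, this differs from $\Delta_{\bar g}W$ by at most $C\varepsilon W$. The curvature tensors of $g_Y$ and $\bar g$ differ by at most $C(|\nabla^2h|+|\nabla h|^2+|\Rm||h|)\leq C\varepsilon$, again with constants independent of the dimension. So for small $\varepsilon$,
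\[ -\Delta_{g_Y}W-2\lambda_{g_Y}W\geq\tfrac14W. \]
The function $W$ is $G$-invariant. For a compactly supported tensor $h'$ on a quotient of $Y$ we get
\[ \int|\nabla h'|^2\geq\int\big|d|h'|\big|^2\geq\int\frac{-\Delta W}W|h'|^2\geq\int\big(2\lambda_{g_Y}+\tfrac14\big)|h'|^2, \]
that is $L\geq\frac14$.

Finally fix $T$ and the $m_i$, so that $|df|$ is bounded. Near infinity $Lh+Q(h)=0$, and elliptic estimates on unit balls of $X$ give $|\nabla^jh|\leq C_je^{-3f/4}$ for all $j$. The integral
\[ \int e^{-3f/2}e^f\vol_b=\int\prod w_i^{-d_i/2}\vol_b \]
converges as soon as all $d_i>2$. This is the first condition of definition \ref{def:cap}.
\end{proof}

The proof of theorem \ref{thm:B} is complete.

\section{The lattices}
\label{sec:lattices}

We write $H^m$ for the hyperbolic space of dimension $m$. We take $X=X_1\times X_2$ and a prime $k\geq5$ as follows.
\begin{itemize}
\item[(I)] If $n=2r\geq8$, then $X_1=(H^2)^2$, $X_2=(H^2)^{r-2}$ and $k>r$.
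\item[(II)] Fix $k\geq k_0(5)$ with $k>5$, and put $m_0=\max(m_0(5,k),5)$ and $n_0=5m_0+2$. Any $n\geq n_0$ can be written $n=3m+2m'$ with $m,m'\geq m_0$, and we take $X_1=(H^m)^3$ and $X_2=(H^{m'})^2$.
\end{itemize}

\subsection{The quadratic forms}

Let $c=2\cos(2\pi/k)$, and let $F\subset\R$ be a totally real field of degree at least $r$ over $\Q(c)$. We construct a lattice for each of the two spaces $X_j=(H^m)^a$, and we omit the index $j$ for the moment.

Choose embeddings $\iota_1,\dots,\iota_a$ of $F$ which fix $c$. There are other embeddings, because $c\notin\Q$. Choose $\alpha\in\cO_F$ which is positive under $\iota_1,\dots,\iota_a$ and negative under the others. The form
\[ \mathbf q=-\alpha x_0^2+(x_1^2+cx_1x_2+x_2^2)+x_3^2+\cdots+x_m^2 \]
has signature $(m,1)$ at $\iota_1,\dots,\iota_a$ and is definite at the other places. Let $\Lambda$ consist of the elements of $SO(\mathbf q,\cO_F)$ which lie in the identity component at every place. It is a cocompact irreducible lattice in $SO_0(m,1)^a$ \cite[Chapter 4]{PR94}.

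On the plane $N$ of the coordinates $x_1,x_2$, the form $\mathbf q$ is the norm of $x_1+\zeta x_2$, where $\zeta=e^{2\pi i/k}$. Multiplication by $\zeta$ on $N$, extended by the identity on $N^\perp$, is an element $\sigma\in\Lambda$. It acts on each factor $H^m$ as a rotation of angle $2\pi/k$.

We only use prime ideals of $F$ which are unramified and prime to $2k$ and to both elements $\alpha$. The corresponding principal congruence subgroups of $\Lambda$ are torsion free. Strong approximation for the spin group \cite[Theorem 7.12]{PR94} gives the following fact. For two such primes $\fl\neq\fp$, the reduction of $\Lambda$ modulo $\fl\fp$ contains $\Omega_\fl\times\Omega_\fp$, where $\Omega$ is the kernel of the spinor norm, of index $2$ in the finite special orthogonal group.

Fix $\fl$ and an integer $\nu\geq1$. We let $\fp$ vary among the primes above the rational primes $p\equiv1+k^\nu \bmod k^{\nu+1}$, and we call $q$ its norm. The largest power $k^v$ of $k$ dividing $q-1$ satisfies $k^\nu\leq k^v\leq k^\nu[F:\Q]$. Modulo $\fp$, the element $\sigma$ has two simple eigenvalues $\bar\zeta^{\pm1}\in\mathbb F_q$, whose eigenlines are isotropic and span $N$. An isometry $\gamma$ which commutes with $\sigma$ modulo $\fp$ acts on these lines by scalars $\vartheta(\gamma)^{\pm1}$. Define
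\begin{align*}
\Gamma''&=\{\gamma\in\Lambda(\fl):\ \gamma\sigma\equiv\sigma\gamma \bmod\fp\},\\
\Gamma'&=\{\gamma\in\Gamma'':\ \text{the order of }\vartheta(\gamma)\text{ is prime to }k\}.
\end{align*}
Both groups are normalized by $\sigma$. Since $\Omega_\fp$ contains all the elements of odd order, $[\Gamma'':\Gamma']=k^v$. Let $\cS$ be the set of elements of finite order in the coset $\Gamma'\sigma$. It is invariant under conjugation by $\Gamma''$.

\begin{lem}\label{lem:torsion}
\begin{enumerate}
\item Each $\tau\in\cS$ acts on each factor $H^m$ as a rotation of angle $\pm2\pi/k$ around a subspace of codimension $2$, and $\tau\equiv\sigma\bmod\fp$.
\item The set $\cS$ contains at least $k^\nu$ conjugacy classes under $\Gamma'$.
\item The set $\cS$ contains a $\Lambda$-conjugate of $\sigma^{-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $\tau^k\in\Gamma'$, so $\tau^k=1$. The $k$-th roots of unity remain distinct modulo a prime above $\fl$, and $\tau\equiv\sigma\bmod\fl$. So $\tau$ and $\sigma$ have the same characteristic polynomial, which proves the first statement. Write $\tau=\gamma\sigma$ and reduce modulo $\fp$. Then $\gamma^k=1$, so $\vartheta(\gamma)=1$ and $\tau=\sigma$ on $N$. On $N^\perp$ all the eigenvalues of $\tau$ are then equal to $1$, and $\tau$ is semisimple, so it is the identity there.

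(2) Consider the elements $\gamma\sigma\gamma^{-1}$ for $\gamma\in\Gamma''$. An element of $\Gamma''$ which commutes with $\sigma$ preserves $N$. It acts there with finite order, because $\mathbf q|_N$ is totally definite, and therefore trivially, because it is congruent to $1$ modulo $\fl$. So it lies in $\Gamma'$. Hence distinct cosets of $\Gamma'$ give distinct classes.

(3) Over either residue field, $N$ contains a vector $x$ with $\mathbf q(x)=-\alpha$. The product of the reflections in $x$ and in the vector $(1,0,\dots,0)$ lies in $\Omega$ and conjugates $\sigma^{-1}$ to $\sigma$. So there is $\gamma\in\Lambda$ with $\gamma\sigma^{-1}\gamma^{-1}\equiv\sigma\bmod\fl\fp$, and this element is in $\cS$.
\end{proof}

\subsection{The orbifolds}

From now on $\Lambda$, $\Gamma'$, $\Gamma''$, $\cS$ denote the products of the corresponding objects for $X_1$ and $X_2$. We put $\sigma=(\sigma_1,\sigma_2)$ and
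\[ \Gamma=\Gamma'\rtimes\langle\sigma\rangle . \]
A nontrivial stabilizer in $\Gamma$ has order $k$ and has a unique generator in $\cS$. So the set of points with nontrivial stabilizer is the disjoint union $\tilde\Sigma$ of the fixed sets $Z_\tau$, for $\tau\in\cS$. The singular locus of $\Gamma\backslash X$ is $\Sigma=\Gamma'\backslash\tilde\Sigma$.

\begin{prop}\label{prop:orbifold}
When $q\to\infty$, the minimal distance between two distinct $Z_\tau$ tends to infinity, and the volume of $\Sigma$ (its cardinality in case (I)) remains bounded. Moreover $L\geq\frac3{16}$ on $\Gamma'\backslash X$.
\end{prop}
\begin{proof}
For each $D$, the cocompact lattice $\Lambda$ has finitely many conjugacy classes of elements which move some point by at most $D$. For large $q$ the only one in $\Lambda(\fp)$ is the identity. If $\tau\neq\tau'$, then $\tau^{-1}\tau'$ is a nontrivial element of $\Lambda(\fp)$, and it moves a point $x\in Z_{\tau'}$ by at most $2d(x,Z_\tau)$. This proves the first statement.

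Suppose that $\gamma\in\Lambda(\fl)$ maps a point of $Z_\tau$ into $Z_{\tau'}$. Then $\gamma\tau\gamma^{-1}$ and $\tau'$ have a common fixed point and lie in the same coset of the torsion free group $\Lambda(\fl)$, so they are equal. Reducing modulo $\fp$ we get $\gamma\in\Gamma''$. So $\Gamma''\backslash\tilde\Sigma$ is a union of components of the fixed set of $\sigma$ in the compact manifold $\Lambda(\fl)\backslash X$, which does not depend on $\fp$. Since $[\Gamma'':\Gamma']$ is bounded, so is the volume of $\Sigma$.

In case (II) the bound on $L$ follows from lemma \ref{lem:bochner}. In case (I), each spin group is the group of elements of norm $1$ in a quaternion division algebra over $F$, and $\Gamma'_j$ contains the image of a congruence subgroup $\Theta$. We use the following theorem of Jacquet-Langlands and Gelbart-Jacquet \cite{JL70,GJ78}, see also the introduction of \cite{KS09}. If $\bigotimes\pi_l$ is a nontrivial irreducible subrepresentation of $L^2(\Theta\backslash SL_2(\R)^a)$, then each spherical factor $\pi_l$ has Laplace eigenvalue at least $\frac3{16}$.

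Let $h$ be a section of $S^2_0T_i^*$, and let $H_l\neq H_i$ be another factor of the same $X_j$. On each slice $\Gamma_j'\backslash X_j$, the section $h$ lifts to a function on $\Theta\backslash SL_2(\R)^a$. This function is invariant under the $l$-th rotation group. It has nonzero weight under the $i$-th, so it is orthogonal to the constants. Hence $\int|\nabla^{(l)}h|^2\geq\frac3{16}\int|h|^2$, and we conclude by lemma \ref{lem:bochner}.
\end{proof}

\section{Gluing}
\label{sec:gluing}

By lemma \ref{lem:torsion}, each $\tau\in\cS$ is conjugate to $\sigma$ by a product of isometries of the $H_i$, which may reverse orientations. The stabilizer of $Z_\tau$ in $\Gamma$ centralizes $\tau$. So it is $\Gamma'_\tau\times\langle\tau\rangle$, where $\Gamma'_\tau\subset\Gamma'$ is identified with a discrete subgroup of $G$ acting freely and cocompactly on $Z$.

By proposition \ref{prop:orbifold} we can choose $R\to\infty$ as $q\to\infty$, so that the tubes of radius $R+2$ around the $Z_\tau$ are disjoint. For each component of $\Sigma$, we replace its tube in $\Gamma\backslash X$ by the corresponding part of $\Gamma'_\tau\backslash Y$. We obtain a closed manifold $M$. It has a metric $\bar g$, equal to $g_Y$ for $\rho\leq R$, to
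\[ g_X+\chi(\rho-R)(g_Y-g_X) \]
for $R\leq\rho\leq R+1$, and to $g_X$ elsewhere. Here $\rho$ is the distance to $\Sigma$.

The curvature of $\bar g$ and its derivatives are bounded independently of $q$, and its injectivity radius is bounded below. Indeed all the groups $\Gamma$ lie in the fixed cocompact lattice $\Lambda$, so an element which moves a point by a sufficiently small distance has a fixed point nearby.

\begin{lem}\label{lem:gap}
There is $\kappa'>0$ such that $L_{\bar g}\geq\kappa'$ on $M$ for all large $q$. In case (II) the same bound holds on all finite covers of $M$.
\end{lem}
\begin{proof}
Choose functions with $\chi_1^2+\chi_2^2=1$ and $|d\chi_j|\leq C/R$, where $\chi_1$ is supported in $\{\rho\leq R\}$ and $\chi_2$ in $\{\rho\geq R/2\}$. Then
\[ \int\langle Lh,h\rangle=\sum_j\int\langle L(\chi_jh),\chi_jh\rangle-\sum_j\int|d\chi_j|^2|h|^2 . \]
The term with $\chi_1h$ is bounded below by definition \ref{def:cap}. The tensor $\chi_2h$ lifts to $\Gamma'\backslash X$. There $L\geq\frac3{16}$ and the curvature is bounded, so the quadratic form of $L$ controls the $H^1$ norm. This remains true for $\bar g$, because $\bar g-g_X\to0$ in $C^2$ on the support of $\chi_2$. In case (II), definition \ref{def:cap} and lemma \ref{lem:bochner} give the same two bounds on any finite cover.
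\end{proof}

\begin{prop}\label{prop:glue}
For large $q$ there is a metric $g$ on $M$ with $\Ric_g=-g$, and $g-\bar g\to0$ in $C^2$ when $q\to\infty$. In case (II) it is strictly stable on every finite cover of $M$.
\end{prop}
\begin{proof}
Fix an integer $l>n/2$. Since the geometry is uniformly bounded, the elliptic estimates, the embedding $H^l\subset C^0$ and the multiplication in $H^l$ have constants independent of $q$. With lemma \ref{lem:gap}, the selfadjoint operator $L:H^{l+2}\to H^l$ has a uniformly bounded inverse.

The error $e=\Ric_{\bar g}+\bar g$ is supported in $\{R\leq\rho\leq R+1\}$. So $\|e\|^2_{H^l}$ is at most $C\vol(\Sigma)$ times the tail of the convergent integrals in definition \ref{def:cap}. It tends to $0$ by proposition \ref{prop:orbifold}. The contraction principle applied to (\ref{eq:E}) gives a solution of $\mathcal E(h)=0$ with $\|h\|_{H^{l+2}}\leq C\|e\|_{H^l}$. It is smooth, and $g=\bar g+h$ is Einstein by lemma \ref{lem:gauge}. The last statement follows from lemma \ref{lem:gap}, since $h$ is small in $C^2$.
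\end{proof}

\section{Topology and holonomy}
\label{sec:holonomy}

\subsection{The fundamental group}

\begin{prop}
The group $\pi_1(M)$ is finite, and the universal cover $\tilde M$ satisfies $b_2(\tilde M)\geq k^\nu$.
\end{prop}
\begin{proof}
The exceptional locus of $M$ is a cooriented submanifold of codimension $2$. Its complement is diffeomorphic to $\Gamma\backslash(X\setminus\tilde\Sigma)$, which has fundamental group $\Gamma$ because $\tilde\Sigma$ has codimension $2r>2$. The meridians represent the elements of $\cS$. So $\pi_1(M)=\Gamma/\Gamma_0$, where $\Gamma_0$ is the normal subgroup generated by $\cS=\cS_1\times\cS_2$.

By lemma \ref{lem:torsion} there are $\tau_1\neq\tau_1'$ in $\cS_1$, and $\Gamma_0$ contains $(\tau_1^{-1}\tau_1',1)$. So $\Gamma_0\cap\Gamma'_1$ is an infinite normal subgroup of $\Gamma_1'$. The theorem of Margulis \cite[Chapter IV]{Mar91} says that an infinite normal subgroup of an irreducible lattice, in a connected semisimple group of rank at least $2$ with finite centre and no compact factor, has finite index. It applies to $\Gamma_1'$, and in the same way to $\Gamma'_2$. So $\Gamma_0$ has finite index in $\Gamma$.

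The exceptional locus has at least $k^\nu$ components, by lemma \ref{lem:torsion}. Each contains a projective line, which has intersection number $-k$ with this component and $0$ with the others. Hence $b_2(\tilde M)\geq b_2(M)\geq k^\nu$.
\end{proof}

\subsection{The holonomy}

\begin{prop}
For large $q$ the holonomy of $(\tilde M,g)$ is $SO(n)$.
\end{prop}
\begin{proof}
Suppose that this fails along a sequence $q\to\infty$. The manifold $\tilde M$ is closed and simply connected with $\Ric<0$, so it is not symmetric. By Berger's theorem \cite[10.92]{Bes87} it is reducible, quaternion-Kähler or Kähler, and we can suppose that the same case occurs along the whole sequence.

For each $\tau$ the simply connected region $\{\rho\leq R\}\subset Y$ maps to $\tilde M$, and the pullback of $g$ converges to $g_Y$ in $C^2$. So parallel tensors of bounded norm on $\tilde M$ converge, along a subsequence, to parallel tensors on $Y$. Applied to an orthogonal projection, this excludes the reducible case by lemma \ref{lem:irred}.

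Far from $\Sigma$ the curvature tensor of $g$ is arbitrarily close to that of $X$, whose curvature operator on $\Lambda^2$ has the eigenvalues $0$ and $-\delta_i$. For a quaternion-Kähler metric with $\Ric=-g$, the curvature operator on $\mathfrak{sp}(1)$ is that of the quaternionic hyperbolic space \cite[Chapter 14]{Bes87}, namely $-n/(n+8)\in(-1,-\frac12]$. Since $\delta_i=1$ or $\delta_i\leq\frac14$, this case is excluded too.

It remains to exclude a parallel orthogonal complex structure $J$. It commutes with the curvature endomorphisms. So if $A$ and $q$ are large, then at each point of $\{\rho\geq A\}$ it is close to a complex structure commuting with $\bigoplus\mathfrak{so}(T_i)$. In case (II) there is none, since such an endomorphism is a real scalar on each $T_i$.

In case (I) these are the $2^r$ structures $J_\epsilon$, $\epsilon\in\{\pm\}^r$, obtained by choosing an orientation of each factor. They are $\Gamma$-invariant. The preimage of $\{\rho\geq A\}$ in $\tilde M$ is connected, because $\Gamma\to\pi_1(M)$ is onto. So $J$ is close to a single $J_\epsilon$ on all of it, and we can suppose that $\epsilon$ does not depend on $q$.

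On the cap at $\tau$, the structure $J$ converges to a parallel complex structure $J'$. The Ricci form of the cap is $-\omega_Y$, so its complex structure $J_Y$ lies in the holonomy algebra and commutes with $J'$. Then $J'J_Y$ is a parallel symmetric involution, and $J'=\pm J_Y$ by lemma \ref{lem:irred}. On $\{\rho=A\}$ we have $J_Y=J_{\epsilon(\tau)}$, where $\epsilon(\tau)$ is the choice of orientations for which $\tau$ rotates every factor by $+2\pi/k$. Therefore $\epsilon=\pm\epsilon(\tau)$.

Apply this to $\tau=(\sigma_1,\sigma_2)$ and to the element $\tau'=(\gamma\sigma_1^{-1}\gamma^{-1},\sigma_2)$ given by lemma \ref{lem:torsion}(3). Since $\gamma$ preserves the orientation of each factor, $\epsilon(\tau)$ and $\epsilon(\tau')$ are opposite on $X_1$ and equal on $X_2$. So $\epsilon(\tau')\neq\pm\epsilon(\tau)$, which is a contradiction.
\end{proof}

The integer $\nu$ was arbitrary, so the manifolds $(\tilde M,g)$ have all the properties stated in theorem \ref{thm:A}.

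\end{document}
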